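\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\cc}{{\mathbb C}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\eps}{\varepsilon}
\newcommand{\End}{\mathop{\rm End}\nolimits}
\newcommand{\Hom}{\mathop{\rm Hom}\nolimits}
\newcommand{\Spec}{\mathop{\rm Spec}\nolimits}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theorembodyfont{\upshape}
\newtheorem{defn}[thm]{Definition}

\newenvironment{pf}{\begin{trivlist}\item[]{\sc Proof.}}%
            {\nolinebreak $\Box$ \end{trivlist}}

\title{Super-rigid Curves and the Exponential Growth\\ of Isolated Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

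\begin{document}
\sloppy

\maketitle

\begin{abstract}
We prove that a simply connected Calabi-Yau threefold with one
super-rigid rational curve contains exponentially many isolated curves
of bounded genus: at least $e^{cd}$ of degree at most $d$. This is the
order of growth which Bershadsky, Cecotti, Ooguri and Vafa predicted for
Gromov-Witten invariants. The threefold need not be general in moduli,
be a complete intersection, or have a mirror. The curves are obtained by
lifting Frobenius morphisms to characteristic zero.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $Y$ denotes a simply connected smooth projective threefold
over $\cc$ with trivial canonical bundle. Degrees are taken with respect
to an ample divisor $H$. A smooth rational curve $R\subset Y$ is
\emph{super-rigid} if $N_{R/Y}\cong\O(-1)\oplus\O(-1)$.

We call a stable map to $Y$ \emph{isolated} if it is an isolated point
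of its moduli space. Such a map contributes positively to the
Gromov-Witten invariant and survives in all small deformations of $Y$.
Let $I_g(d)$ be the number of curves in $Y$ which are images of isolated
stable maps of genus at most $g$ and degree at most $d$.

Our main result (Theorem~\ref{main}) is that, if $Y$ contains a
super-rigid rational curve, then there are $g_0$ and $c>0$ such that
\[
I_{g_0}(d)\ \geq\ e^{cd}\qquad\text{for all large $d$}.
\]

Behrend and Bryan \cite{BB} computed the contribution to
Donaldson-Thomas theory of cycles supported on disjoint super-rigid
curves, and matched it with Gromov-Witten theory. Pardon \cite{Pardon}
has since matched the two theories in all classes. These comparisons do
not say how many curves there are. In fixed genus the Gromov-Witten
invariants are predicted to grow exponentially with the degree
\cite{BCOV}, because of the conifold singularity of the mirror family;
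see \cite{AKP} for recent numerical evidence.

The existence theorems known to us give much less. Clemens
\cite{Clemens} and Katz \cite{Katz} found super-rigid curves of
unbounded degree on the general quintic. Kley \cite{Kley} and Knutsen
\cite{Knutsen} found isolated smooth curves of small genus and unbounded
degree on general complete intersections. These constructions specialize
the threefold until it contains a suitable K3 surface. Here $Y$ is
fixed, and may well be rigid.

Our theorem falls short of the prediction in two ways. It does not bound
the Gromov-Witten invariants from below, since non-isolated maps may
contribute negatively. Also, $g_0$ is large and depends on $Y$, and our
curves may be reducible, though the number of their components is
bounded.

\subsection{Lifting Frobenius}

Take a curve $C\subset Y$ meeting $R$ and reduce modulo a large prime
$p$. Composing with Frobenius gives a map of the same genus and $p$
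times the degree, which meets $R$ with multiplicity $p$. In
characteristic zero this contact splits into $p$ points, and we glue in
a copy of $R$ at about half of them. The genus is unchanged, and there
are about $2^p$ choices.

For this to work, a linear problem in characteristic $p$ has to be
non-degenerate. We arrange this in Section~3 by attaching to $C$ a
bounded number of rigid curves, taken from a finite list which does not
depend on $p$. The list is built in Section~2, and the lifting is done
in Section~4.

Several ideas are borrowed. Raising the degree by Frobenius is due to
Mori \cite{Mori}. Lifting isolated stable maps, and rigidifying them
with extra components, are the methods of \cite{BHT,LL} for K3 surfaces.
Teeth are used to improve normal bundles in \cite{GHS}. Our grid is a
variant of von Staudt's constructions (compare \cite{Vakil}), and the
divided differential of a lifted Frobenius is as in \cite{DI}.

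\section{A supply of rigid curves}

\subsection{Linear curves}

Fix a super-rigid curve $R\subset Y$. The holonomy of $Y$ is $SU(3)$
\cite{Beauville}. Hence $T_Y$ is slope stable, and
$H^0(T_Y)=H^1(\O_Y)=H^2(\O_Y)=0$. For a very ample $L$, a \emph{linear
curve} will be a smooth complete intersection of two members of $|L|$.

\begin{lem}\label{stable}
There is a very ample $L$, with $h^0(L)\geq12$, such that $T_Y$ is
stable on the general linear curve meeting $R$.
\end{lem}
\begin{pf}
By the Mehta-Ramanathan theorem \cite[7.2.8]{HL}, there is a very ample
$aH$ such that $T_Y$ is stable on general surfaces $S_i\in|aH|$. By
Bogomolov's theorem \cite[7.3.5]{HL}, for large $m$ it is stable on
every smooth curve cut out on $S_i$ by a member of $|maH|$. Put $L=maH$.
Let $S'\in|L|$ be general through a point of $S_1\cap R$, and let
$C_0=(S_1\cup\dots\cup S_m)\cap S'$.

The curve $C_0$ is nodal, and $T_Y$ is stable of degree zero on each
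component. So a subsheaf of $T_Y|_{C_0}$ of constant rank $i=1,2$ has
Euler characteristic less than $i\chi(\O_{C_0})$. By properness of the
Quot scheme, this also holds on nearby curves. Finally, the pencils in
$|L|$ with a base point on $R$ form an irreducible family.
\end{pf}

Put $V=H^0(L)$ and $\dim V=n+1$. By Kodaira vanishing and Serre duality,
$H^1(L^i)=H^2(L^i)=0$ for all $i\in\zz$. Hence on $S=\{s=0\}\in|L|$ we
have $H^0(S,L)=V/s$ and $H^1(S,L^{-1})=0$. The linear curve $A$ defined
by $U\subset V$ has genus $g=L^3+1$, and
\[
K_A=L^2|_A,\qquad N_A=L|_A^{\oplus2},\qquad H^0(N_A)=\Hom(U,V/U)\,.
\]
From now on $g$ denotes this genus.

\subsection{Frames}

\begin{defn}
A \emph{frame} $\Gamma$ is a set consisting of $R$ and some linear
curves. An \emph{incidence} is a pair $A,A'\in\Gamma$ with a common
point $y$ at which their tangent lines differ. A \emph{motion} of
$\Gamma$ is a family $\xi_A\in H^0(N_A)$, $A\in\Gamma$, such that at
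each incidence $\xi_A$ and $\xi_{A'}$ have the same image in
$T_yY/(T_yA+T_yA')$. The frame is \emph{rigid} if it is finite and has
no non-zero motion.
\end{defn}

\begin{defn}
Let $0\neq\eta\in T_yY$. A \emph{tooth} at $(y,\eta)$ is an unramified
stable map $T\to Y$ without first order deformations, together with a
smooth point of $T$ which maps to $y$ with tangent line $\cc\eta$. We
require each component of $T$ to be either an \'etale cover of a linear
curve, or a copy of $R$ attached at a single point to such a cover.
\end{defn}

\begin{lem}\label{tooth}
Let $A$ be a linear curve in a rigid frame $\Gamma$. Then there is a
tooth at every non-zero tangent vector of $A$.
\end{lem}
\begin{pf}
We first note that a linear curve $A'$ has connected \'etale covers of
arbitrarily large degree on which $N_{A'}$ gains no new sections.
Indeed, $L|_{A'}$ has degree $g-1$, so the line bundles $M$ of degree
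zero with $H^0(A',L\otimes M)\neq0$ form a divisor in the Jacobian. For
a prime $l$, its $1/l$-neighborhood has volume $O(l^{-2})$, so it
contains $O(l^{2g-2})$ points of order $l$. There are more than
$l^{2g-1}$ subgroups of order $l$. For large $l$, one of them meets the
divisor only at the origin, and we take the corresponding cyclic cover.

Each incidence $e$ defines a linear form $\Lambda_e$ on
$\bigoplus_{A'\in\Gamma}H^0(N_{A'})$. By rigidity, some of these form a
basis of the dual space. Replace each linear curve by a cover as above,
and glue the covers at the chosen incidences. We use a different sheet
for each incidence, and a new copy of $R$ for each incidence on $R$.
This gives an unramified map from a nodal curve to $Y$.

Consider a first order deformation of this map. Let $z,z'$ be
coordinates on the branches at the node $e$, and let the node deform to
$zz'=t_e\eps$. On the first branch we obtain a meromorphic normal field
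with polar part $t_e\partial_{z'}/z$, and symmetrically on the second.
The volume form identifies $\Lambda^2N$ with the canonical bundle of
each component. Pair the meromorphic fields with arbitrary holomorphic
ones and apply the residue theorem. The two branches of a node enter
with opposite signs, so after scaling the $\Lambda_e$ we get
$\sum t_e\Lambda_e=0$. Thus all $t_e$ vanish. The normal fields are then
holomorphic and are killed by all $\Lambda_e$, so they vanish too.

Let $T$ be the connected component containing the cover of $A$. If the
degree of this cover is large, then every point of $A$ has a preimage
which is not a node.
\end{pf}

\subsection{The grid}

Let $s_0,\dots,s_n$ be a basis of $V$ and put $x_i=s_i/s_0$. By a
\emph{form} we mean, in this subsection, one of the functions $\pm x_i$
or $x_i-x_k$, where $1\leq i,k\leq n$ and $i\neq k$. For a form $\ell$,
write
\[
S(\ell,a)=\{(\ell-a)s_0=0\}\,,\qquad S_0=\{s_0=0\}\,.
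\]
We only consider bases for which $s_0$, together with any at most three
independent sections $\ell s_0$, cuts $Y$ transversally. In particular,
four such sections have no common zero. By Bertini's theorem this is a
dense open condition.

We view $D\in\End(V)/\cc$ as the vector field on $\pp^n$ with
$Dx_i=(Ds_i-x_iDs_0)/s_0$. For general $y\in Y$ and a set $I$ of four
indices, the condition $(Dx_i(y))_{i\in I}\in dx_I(T_yY)$ is one linear
equation $\Lambda_{y,I}(D)=0$. For general $r\in R$, the condition
$(Dx_1(r),Dx_2(r))\in d(x_1,x_2)(T_rR)$ is one non-trivial linear
equation $\Lambda_r(D)=0$. Put $q=(n+1)^2-1$.

\begin{lem}\label{coordinates}
There are a basis, a point $r\in R$, and pairs $(y_m,I_m)$ for
$2\leq m\leq q$, such that:
\begin{itemize}
\item[(i)] $\Lambda_r$ and the $\Lambda_{y_m,I_m}$ are a basis of the
dual of $\End(V)/\cc$;
\item[(ii)] $x_1(r)$, $x_2(r)$, and $x_i(y_m)$ for $i\in I_m$, are
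integers;
\item[(iii)] at each of these points, the corresponding level surfaces
and their pairwise intersections are smooth, and at $y_m$ any three of
the surfaces are transverse;
\item[(iv)] the level curve $C$ of $(x_1,x_2)$ through $r$ is not
tangent to $R$ at $r$, and $T_Y|_C$ is stable.
\end{itemize}
\end{lem}
\begin{pf}
If all $\Lambda_{y,I}$ kill $D$, then $D$ is tangent to $Y$. Since
$H^0(T_Y)=0$ and $Y$ spans $\pp^n$, it is zero. So we can choose the
$I_m$ in such a way that (i) holds somewhere. Let $\mathcal G$ be the
variety of bases up to scale. The numbers in (ii) define a rational map
from $\mathcal G\times R\times Y^{q-1}$ to $\cc^2\times(\cc^4)^{q-1}$.
Both sides have dimension $4q-2$, and (i) says that the differential is
injective. So the map is dominant. Conditions (i), (iii) and (iv) hold
on a dense open set, the last by Lemma~\ref{stable}. The image of this
set contains an integer point.
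\end{pf}

Fix these choices. Let $\Sigma_h$ consist of $S_0$ and the smooth
surfaces $S(\ell,a)$ with $a\in\zz$, $|a|\leq h$. Let $\Gamma_h$ be the
frame consisting of $R$ and all linear curves $S\cap S'$ with
$S,S'\in\Sigma_h$. We allow $h=\infty$.

We will use the following fact repeatedly. Suppose we ask that
$S(\ell,b)$ be smooth, or be transverse to a given smooth surface or
curve of the grid defined by forms independent of $\ell$. This excludes
only boundedly many $b$, with a bound independent of $h$. Indeed, along
$S_0$ the transversality holds by our condition on the basis, and
elsewhere we only exclude critical values of a function of bounded
degree.

\begin{lem}\label{surfaces}
Let $h$ be large and let $\xi$ be a motion of $\Gamma_h$. For each
$S=\{s=0\}$ in $\Sigma_h$ there is a unique $\delta s\in V/s$ which
restricts to $\xi_A(s)$ on every linear curve $A\in\Gamma_h$ in $S$.
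\end{lem}
\begin{pf}
Given at most four such curves in $S$, there is another which meets them
transversally and misses their mutual intersections. To find it, take an
index $l$ not occurring in the forms involved, which is possible as
$n\geq11$, and intersect $S$ with a suitable $S(x_l,b)$.

Choose transverse curves $A_1,A_2$ in $S$. The sections $\xi_{A_i}(s)$
agree on $A_1\cap A_2$. Since $H^0(S,L^{-1})=H^1(S,L^{-1})=0$, they
extend to a unique $\delta s\in H^0(S,L)$. If a third curve $A$ is
transverse to both and misses $A_1\cap A_2$, then $\delta s-\xi_A(s)$
has $2\deg L|_A$ zeros on $A$, and so vanishes. For arbitrary $A$, add
successively curves $A_3$ and $A_4$ to $A,A_1,A_2$ as in the first
paragraph. The argument applies to $A_3$ and $A_4$, and then, with these
in place of $A_1$ and $A_2$, to $A$.
\end{pf}

The $\delta s$ determine the motion. Moreover, $\delta s$ vanishes as
soon as it vanishes on two distinct linear curves in $S$.

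\begin{lem}\label{grid}
The frame $\Gamma_h$ is rigid for all large finite $h$.
\end{lem}
\begin{pf}
Suppose that a motion of $\Gamma_{h+1}$ vanishes on $\Gamma_h$. Let
$S=S(\ell,h+1)$ be smooth, and write $\ell$ as a sum $\ell'+\ell''$ of
two forms. For at least two values $1\leq b\leq h$, the curve
$S(\ell',b)\cap S(\ell'',h+1-b)\subset S$ belongs to $\Gamma_h$. So
$\delta s=0$, and the motion is zero. Thus restriction of motions is
injective for large $h$. By finite dimensionality it is eventually
bijective, and it suffices to show that a motion of $\Gamma_\infty$
vanishes.

Define $D\in\End(V)$ by letting $Ds_0$ lift $\delta s_0$, and letting
$Ds_i$ lift $\xi_A(s_i)$ for $A=\{s_0=s_i=0\}$. This curve lies on
every $S(x_i,a)$. So whenever $S(x_i,a)$ is smooth, there is a number
$\eps_i(a)$ with
\[
(\delta-D)(s_i-as_0)\equiv\eps_i(a)\,s_0\,.
\]
Fix $k\neq i$. Call $(a,b)$ good if $S(x_i,a)$, $S(x_k,b)$,
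$S(x_i-x_k,a-b)$ and their common curve are smooth. Put $c=a-b$.
Restricting to the common curve shows that
\[
(\delta-D)(s_i-s_k-cs_0)\equiv\alpha(c)\,s_0+\beta(c)\,s_k\,,\qquad
\eps_i(a)-\eps_k(b)=\alpha(c)+\beta(c)\,b\,.
\]
Restricting to $\{s_0=s_i-s_k=0\}$ shows that $\beta$ does not depend on
$c$. Hence
\[
\eps_i(a+t)-\eps_i(a)=\eps_k(b+t)-\eps_k(b)+\beta t
\]
whenever $(a,b)$ and $(a+t,b+t)$ are good. If the left side is defined,
this holds for all but finitely many $b$. So the left side depends only
on $t$, and $\eps_i$ is an affine function on its cofinite domain in
$\zz$. Changing $Ds_i$ by a combination of $s_0$ and $s_i$, we may
assume that $\eps_i=0$ for all $i$.

The motion now agrees with $D$ on the smooth surfaces $S(x_i,a)$. Split
$I_m$ into two pairs. The incidence at $y_m$ of the two corresponding
curves gives $\Lambda_{y_m,I_m}(D)=0$, and the incidence of $C$ with $R$
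gives $\Lambda_r(D)=0$. So $D$ is scalar, and $\delta s=0$ on the smooth
$S(x_i,a)$. Every other surface of the grid contains two linear curves
cut out by these. Hence the motion is zero.
\end{pf}

\begin{prop}\label{supply}
There are infinitely many $y\in C$ such that teeth exist at $(y,\eta)$
for a Zariski dense set of $\eta\in T_yY$.
\end{prop}
\begin{pf}
Call $y$ a vertex if $x_1,x_2,x_3$ are local coordinates at $y$ with
integer values, and their three level surfaces and three level curves
through $y$ are smooth. Vertices are Zariski dense in $Y$, and
infinitely many lie on $C$.

Let $A$ be a linear curve through $n-1$ linearly independent vertices.
For large $h$, a motion of $\Gamma_h\cup\{A\}$ vanishes on $\Gamma_h$.
At each of these vertices, $T_yA$ and the tangents of two of the level
curves span $T_yY$, so $\xi_A$ vanishes there. Thus $\xi_A=0$, and
Lemma~\ref{tooth} applies to $A$. If we fix one vertex $y\in C$ and vary
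the others, we obtain a dense set of linear curves through $y$.
\end{pf}

\section{The calculation in characteristic $p$}

\subsection{Reduction}\label{reduction}

Fix a finite set $P\subset C\setminus\{r\}$ of points as in
Proposition~\ref{supply}. Its size must exceed a bound depending only on
$g$, which will be apparent below. For each $y\in P$, fix a finite set
$\Omega_y\subset T_yY\setminus T_yC$ of vectors with teeth, such that no
non-zero sextic form vanishes on $\Omega_y$. Fix one tooth for each of
these vectors.

All these data are defined over a smooth $\zz$-algebra contained in
$\cc$. After localizing it, the properties we have listed hold in every
fibre. In particular $T_Y|_C$ is stable, the points of $P\cup\{r\}$ are
distinct, the sextic condition holds, and the teeth have no first order
deformations. For each large prime $p$, this algebra embeds into the
Witt ring $W$ of $k=\overline{\mathbb F}_p$: lift \'etale coordinates at
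a closed point to algebraically independent elements. We keep the same
letters for the resulting objects over $W$ and $k$. From now on,
\emph{bounded} means bounded independently of $p$.

We have $H^1(R,T_Y\otimes\mathrm{Sym}^iN_R^\vee)=0$ for $i\geq1$. By
Grauert's argument \cite{Grauert}, which is valid over $W$, the formal
neighborhood of $R$ is therefore that of the zero section of
$\O(-1)^{\oplus2}$. Choose a standard chart
\begin{equation}\label{chart}
w_0=a/b\,,\qquad u=b\,u^*\,,\qquad v_0=b\,v^*\,,
\end{equation}
where $[a:b]$ are coordinates on $R$ and $u^*,v^*$ have weight $-1$. We
may assume that $r$ is the origin and that $u$ is a coordinate on $C$.
Then $C$ is given by $w_0=\varphi_1(u)$ and $v_0=\varphi_2(u)$, with
$\varphi_i\in uW[[u]]$. Put
\[
w=w_0-\varphi_1(u)\,,\qquad v=v_0-\varphi_2(u)\,,
\]
so that $C$ is the $u$-axis.

For the rest of this section we work over $k$. Let $F:C'\to C$ be the
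relative Frobenius morphism with target $C$, and identify the points of
the two curves. Let $E=F^*(T_Y|_C)$, with its canonical connection
$\nabla$. Write $\xi_N$ for the image in $F^*N_C$ of a section $\xi$ of
$E$.

\subsection{Slopes}

Let $E(\alpha,\beta)$ be the bundle which equals $E$ away from $r$, and
is generated at $r$ by
\[
z^{-\alpha}\partial_w\,,\qquad\partial_u\,,\qquad z^\beta\partial_v\,,
\]
where $z$ is a uniformizer on $C'$. Its degree is $\alpha-\beta$. The
next lemma is a logarithmic version of an estimate in \cite{SB,Sun}.

\begin{lem}\label{slopes}
If $p/3\leq\alpha,\beta\leq2p/3$, then all Harder-Narasimhan slopes of
$E(\alpha,\beta)$ lie within $4g$ of $(\alpha-\beta)/3$.
\end{lem}
\begin{pf}
Let $M$ be a proper step of the filtration, so that $\deg M>-2p/9$. If
$\nabla$ preserved $M$, then by Cartier descent $M$ would generically be
the pullback of a subbundle of $T_Y|_C$. By stability, this would give
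$\deg M\leq-p+\alpha\leq-p/3$. So $\nabla$ induces a non-zero linear map
$M\to(E(\alpha,\beta)/M)\otimes K_{C'}(r)$. Consecutive slopes therefore
differ by at most $2g-1$.
\end{pf}

\subsection{Admissible pairs}

Below, $M$ is always a bundle with $F^*T_C\subset M\subset
E(\alpha,\beta)(D)$, generically equal to $E$, where $D$ is a reduced
divisor not containing $r$. If $t$ is a uniformizer on $C$ and
$F^*t=z^p$, put $\theta=z^{p-1}dz\otimes F^*\partial_t$. The Cartier
operator takes $\theta$ to $dt\otimes\partial_t$. So a change of $t$
alters $\theta$ by $\nabla$ of a regular section of $F^*T_C$.

\begin{defn}
Let $\sigma$ and $\nu$ be rational sections of $K_{C'}\otimes E$ and
$F^*N_C$. The pair $\psi=(\sigma,\nu)$ is \emph{$M$-admissible of weight
$\lambda\in k$} if at every point there is a formal section $\xi$ of $M$
with
\[
\sigma=\lambda\theta+\nabla\xi\,,\qquad\nu=\xi_N\,.
\]
\end{defn}

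The pairs of weight zero are the global sections of
\[
\N(M)=F_*M/T_C\,,
\]
and the local pairs of weight one form a torsor under this sheaf. Note
that $H^1(M)$ surjects onto $H^1(\N(M))$, and that $\chi(\N(M))=\deg M$.

The section $\nu$ can have on the order of $p$ zeros, so it might vanish
on all of $P$. We prevent this by our choice of the pole order at $r$.

\begin{lem}\label{separation}
There are an integer $j$ with $j-p/2$ bounded, and a subset
$P'\subset P$ with $|P'|\geq100^{-6g}|P|$, with the following property.
If $\deg D\leq15g+1$ and $(\sigma,\nu)$ is a non-zero
$E(j,j)(D)$-admissible pair, then $\nu$ vanishes at fewer than
$|P'|/100$ points of $P'$.
\end{lem}
\begin{pf}
Put $m=3g-1$, $\kappa=2m(15g+1)$, $\Delta=18g+6\kappa$, and
$j_i=\lfloor p/2\rfloor+i\Delta$. Suppose that the lemma is false. Try
$j_1,\dots,j_{2m}$ in turn, each time replacing $P$ by the zeros of the
offending $\nu$. We obtain non-zero $E(j_i,j_i)(D)$-admissible pairs
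$\psi_i$, for a common $D$ of degree at most $\kappa$, such that all
$\nu_i$ vanish on a set $Z$ with $|Z|\geq100^{-2m}|P|$.

The $\psi_i$ are linearly independent. For if $\psi_i$ were a
combination of the earlier ones, then $\sigma_i$ would be a section of
\[
K_{C'}\otimes E(j_{i-1}+1,\,j_i-1)(2D)\,,
\]
whose slopes are negative by Lemma~\ref{slopes}. So $\sigma_i=0$. Then
$\nu_i$ is horizontal with poles of order less than $p$, and hence is
pulled back from a section of $N_C=L|_C^{\oplus2}$. As it vanishes on
$Z$, it is zero.

Having weight zero and zero image in $H^1(T_C)$ amounts to $3g-2$ linear
conditions. So suitable combinations of the first $m$ pairs, and of the
last $m$, come from non-zero sections
\[
\xi\in H^0\big(E(j_m,j_1)(D)\big)\,,\qquad
\xi'\in H^0\big(E(j_{2m},j_{m+1})(D)\big)\,.
\]
Both are tangent to $C$ along $Z\setminus D$, so $\xi\wedge\xi'$
vanishes there. By Lemma~\ref{slopes}, the slopes of
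$(\Lambda^2E(j_{2m},j_1))(2D)$ are bounded in terms of $g$. Since $|Z|$
is large, $\xi\wedge\xi'=0$.

So $\xi$ and $\xi'$ span the same line at the generic point. Its
saturations in $E(j_m,j_1)$ and $E(j_{2m},j_{m+1})$ have degree at least
$-\kappa$. They differ only at $r$, so one contains the other. The
smaller lies in the intersection $E(j_m,j_{m+1})$, whose slopes are at
most $4g-\Delta/3<-\kappa$. This is a contradiction.
\end{pf}

\subsection{Choosing the teeth}

Fix such $j$ and $P'$. For $y\in P'$ choose a uniformizer $z$ and a
tangent vector $\tau_y\neq0$ of $C$. In a horizontal frame, a section of
$E(y)$ expands as $\xi=\rho/z+\xi_0+\dotsb$. We call $\rho\in T_yY$ its
\emph{pole}, and put
\[
\langle\xi,\eta\rangle_y=\det(\xi_0,\eta,\tau_y)\,.
\]
Both make sense for admissible pairs.

Let $J$ be a set of pairs $(y,\eta)$, with distinct $y\in P'$ and
$\eta\in\Omega_y$. Let $E_J$ be the following modification of $E(j,j)$:
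for each $(y,\eta)\in J$, allow a simple pole $\rho\in k\eta$ at $y$,
and require $\langle\xi,\eta\rangle_y=0$. It has degree zero.

We consider three linear forms on admissible pairs:
\begin{itemize}
\item[] $\ell_0$, the weight;
\item[] $\ell_1$, the coefficient of $dz\otimes\partial_u$ in $\sigma$
at $r$;
\item[] $\ell_2$, the coefficient of $z^{-j}\partial_w$ in $\nu$ at $r$.
\end{itemize}

\begin{prop}\label{linear}
There is a set $J$, with $|J|\leq15g+2$, such that the $E_J$-admissible
pairs form a line on which none of $\ell_0,\ell_1,\ell_2$ vanishes.
\end{prop}
\begin{pf}
By Lemma~\ref{slopes},
\begin{equation}\label{vanishing}
H^1\big(E_J(D-2r)\big)=0\qquad\text{if $|J|\leq15g$ and $\deg D>21g$}.
\end{equation}

\emph{Step 1.} We make $\N(E_J)$ acyclic. For $J=\emptyset$ we have
\[
h^0(\N(E_J))\leq h^0(E(j,j))+3g-3\leq15g\,.
\]
Suppose that $\N(E_J)$ has a section $\psi\neq0$. Then also
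$H^1(\N(E_J))\neq0$. By (\ref{vanishing}), the connecting map from poles
at $y$ to this group is non-zero for all but at most $21g$ of the unused
points $y$. By Lemma~\ref{separation}, we can choose such a point with
$\nu(y)\neq0$. Choose $\eta\in\Omega_y$ with non-zero image in $H^1$ and
with $\langle\psi,\eta\rangle_y\neq0$. Allowing the pole creates no new
section, and the new condition excludes $\psi$. So adding $(y,\eta)$
lowers $h^0$. After at most $15g$ steps, $h^0=h^1=0$.

\emph{Step 2.} There is now a unique $E_J$-admissible pair $\psi$ of
weight one. For each unused $y\in P'$, the pole gives a surjection from
the space $V_y$ of $E_J(y)$-admissible pairs to $T_yY$, with kernel
$k\psi$. Let $G_y$ be a linear splitting, and put
\[
\beta_y(\eta)=\langle\psi,\eta\rangle_y\,,\qquad
\mu_y(\eta)=\langle G_y\eta,\eta\rangle_y\,.
\]
Consider the forms $\ell_a(\psi)\ell_b-\ell_b(\psi)\ell_a$ whose
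coefficients are not both zero. Such a form is not a multiple of
$\ell_0$, so it is non-zero on the jets $E_J/E_J(-2r)$. By
(\ref{vanishing}), it vanishes on $V_y$ for at most $21g$ points $y$.
Let $Q$ be the set of unused $y\in P'$ for which $\beta_y\neq0$ and none
of these forms vanishes on $V_y$. Then $|Q|\geq\frac34|P'|$.

If we add one pair $(y,\eta)$ with $y\in Q$, then
\[
\phi=\mu_y(\eta)\,\psi-\beta_y(\eta)\,G_y\eta
\]
is admissible, and spans the admissible pairs if it is non-zero. If for
some $y$ the three quadratic forms $\ell_b(\phi)$ in $\eta$ are
non-zero, then we choose $\eta\in\Omega_y$ where their product is
non-zero, and are done.

\emph{Step 3.} Otherwise there are an index $a$ and a subset
$Q'\subset Q$, with $|Q'|\geq|P'|/4$, on which $\ell_a(\phi)$ vanishes
identically. The definition of $Q$ forces $\ell_a(\psi)\neq0$. So we may
normalize the splittings by $\ell_aG_y=0$, which does not change $\phi$.
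For $y\in Q'$ we then have $\mu_y=0$, and $\ell_bG_y\neq0$ for $b\neq a$.

For each $y'\in Q'$ we pick three \emph{test vectors}: $\tau_{y'}$, and
a non-zero vector in $\ker\ell_bG_{y'}$ for each $b\neq a$. For distinct
$y,y'\in Q'$, define bilinear forms
\[
M(\eta,\eta')=\langle G_{y'}\eta',\eta\rangle_y\,,\qquad
M'(\eta,\eta')=\langle G_y\eta,\eta'\rangle_{y'}\,.
\]
We want $M(\cdot,\rho')\neq0$ and $M'(\rho,\cdot)\neq0$ for all test
vectors $\rho'$ at $y'$ and $\rho$ at $y$. By Lemma~\ref{separation},
this fails for at most $\frac6{100}|P'||Q'|$ ordered pairs $(y,y')$. So
it holds for some pair.

Add $(y,\eta)$ and $(y',\eta')$. Where $MM'\neq0$, the admissible pairs
are spanned by
\[
\phi'=MM'\,\psi-\beta_{y'}(\eta')\,M\,G_y\eta
-\beta_y(\eta)\,M'\,G_{y'}\eta'\,.
\]
The polynomial $\ell_a(\phi')=\ell_a(\psi)MM'$ is non-zero. Suppose that
$\ell_b(\phi')$ vanishes identically for some $b\neq a$. Then $M$
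divides $\beta_y(\eta)\,M'\,\ell_b(G_{y'}\eta')$. So the irreducible
factor of $M$ which involves $\eta'$ divides $\ell_b(G_{y'}\eta')$ or
$M'$. In the first case, $M$ vanishes on the test vector in
$\ker\ell_bG_{y'}$. In the second, it vanishes on $\tau_{y'}$, because
$M'$ does. Both are excluded.

Thus $\prod_b\ell_b(\phi')$ is a non-zero form of bidegree $(6,6)$. It
is non-zero at some point of $\Omega_y\times\Omega_{y'}$.
\end{pf}

\section{Lifting to characteristic zero}

\subsection{The deformation ring}

Let $X_0$ be the nodal curve obtained by attaching to $C'$ the teeth
indexed by $J$. Its genus $\gamma$ and its number of components are
bounded. Let $f_0:X_0\to Y_k$ be given by $F$ on $C'$ and by the given
maps on the teeth.

\begin{defn}
Let $A$ be an Artin local $W$-algebra with residue field $k$. A
\emph{deformation} over $A$ consists of a deformation $X$ of $X_0$, a
relative Cartier divisor $B\subset X$ lifting $jr$, and a morphism
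$f:X\setminus\{r\}\to Y$ lifting $f_0$. We require that on the punctured
formal disc at $r$
\begin{equation}\label{local}
w\in b^{-1}A[[z]]\,,\qquad u\in A[[z]]\,,\qquad v\in bA[[z]]\,.
\end{equation}
Here $b$ is the monic polynomial defining $B$, and we write $u,v,w$ also
for the pullbacks of these functions to $A((z))$.
\end{defn}

Along a small extension, $(X,B)$ lifts freely, and $f$ lifts locally: at
$r$ one lifts $bw$, $u$ and $v/b$. Two local lifts differ by a section
of the bundle $\mathcal E$ obtained from $f_0^*T_Y$ by the modification
$E(j,j)$ at $r$. As for stable maps, we obtain tangent and obstruction
spaces whose dimensions differ by
\[
(3\gamma-3)+j+\chi(\mathcal E)=j\,.
\]
There are no infinitesimal automorphisms. So there is a universal
deformation over a ring
\begin{equation}\label{presentation}
\Lambda=W[[t_1,\dots,t_{N+j}]]/(\text{$N$ equations})\,,
\end{equation}
with maximal ideal $\mm$.

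Call a deformation \emph{inseparable} if $pA=0$, the nodes on $C'$ are
not smoothed, and $f$ maps the deformed $C'$ into $C$ with $df=0$.

\begin{lem}\label{small}
Let $A\to A/\eps$ be a small extension. Consider a deformation over $A$
which is inseparable modulo $\eps$, and write $p=\lambda\eps$. Let
$\sigma=df/\eps$, and let $\nu$ be obtained by pulling back the ideal of
$C$ and dividing by $\eps$. Then $(\sigma,\nu)$ is $E_J$-admissible of
weight $\lambda$. If it is zero, the deformation is inseparable.
\end{lem}
\begin{pf}
At a point of $C'$ other than $r$ and the nodes, take formal coordinates
$\phi_1,\phi_2,\phi_3$ on $Y$ over $W$ in which $C$ is the third axis.
Put $\xi_i=f^*\phi_i/\eps$ for $i=1,2$. Write $f^*\phi_3=\sum q_iz^i$,
with $z$ chosen so that this series reduces to $z^p$ over $k$. In its
derivative, the terms with $p\mid i$ contribute $\lambda\eps z^{p-1}$.
The other terms give $\eps$ times the derivative of some
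$\xi_3\in k[[z]]$. This is the required expression. At $r$ we argue in
the same way with $(w,v,u)$, and (\ref{local}) gives $\xi\in E(j,j)$.

At a node $y$, the complete local ring is $A[[z,z']]/(zz'-t)$, with
$t\in\eps A$. Here $z'$ is the coordinate on the tooth $T$. A function
on $Y$ pulls back to
\[
c+\sum_{i\geq1}a_iz^i+\sum_{i\geq1}b_iz'^{\,i}\,.
\]
We have $t^2=0$, and $a_1t=0$ because $dF=0$. So on substituting
$z=t/z'$ no pole appears. Filling in the disc with coordinate $z'$
therefore gives a deformation of the stable map $T\to Y$. By rigidity,
it is the one induced from the given tooth over $W$.

Choose the $\phi_i$ so that the branch of this tooth is the second axis.
Then $c$ and all $b_i$ vanish for $\phi_1$ and $\phi_3$, while $b_1$ is
a unit for $\phi_2$. Now substitute $z'=t/z$. We find that $\xi_1$
vanishes at $y$, that $\xi_3$ is regular, and that $\xi_2$ has polar
part $(b_1t/\eps)z^{-1}$. So $\xi$ is a section of $E_J$. Moreover
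$\nu=0$ forces $t=0$, which gives the last assertion.
\end{pf}

Choose a formal coordinate $z$ at $r$ on the universal curve. As $j$ is
invertible, we may translate it so that
\[
b=z^j+e_2z^{j-2}+\dots+e_j\,,\qquad u=\sum_{i\geq0}u_iz^i\,,
\]
with $e_i,u_i\in\Lambda$.

\begin{prop}\label{ring}
\begin{itemize}
\item[(i)] The ring $\Lambda$ is Cohen-Macaulay of dimension $j+1$, and
$p,e_2,\dots,e_j,u_0$ is a system of parameters.
\item[(ii)] The quotient of $\Lambda$ defined by the condition $b\mid u$
is finite over $W$.
\item[(iii)] The elements $u_1,\dots,u_{p-1}$ lie in $p\Lambda$, and
$u_1/p$ and $u_p$ are units.
\item[(iv)] The series $bw$ is $p$ times a unit of $\Lambda[[z]]$.
\end{itemize}
\end{prop}
\begin{pf}
By Proposition~\ref{linear}, there is no non-zero admissible pair of
weight zero. By Lemma~\ref{small} and induction, every deformation over
a $k$-algebra is inseparable.

Consider a local homomorphism $\Lambda/p\to k[[s]]$. On the deformed
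$C'$, the map $f$ is relative Frobenius followed by an isomorphism onto
$C\times\Spec k[[s]]$. So the deformation of $C'$ becomes trivial after
pullback by Frobenius. As Frobenius is injective on $k[[s]]$, it is
trivial. Since $g\geq2$, we get $f=F$. The teeth are constant by
rigidity. The nodes are constant too, since they map to the
intersections of $C$ with the branches of the teeth. So only $B$ can
vary.

If $b\mid u$, or if $e_2,\dots,e_j,u_0$ map to zero, then $B$ is
supported on the zero locus of $u$, which is the constant section $r$.
In both cases the homomorphism factors through $k$. This proves (ii),
and shows that $\Lambda/(p,e_2,\dots,e_j,u_0)$ is Artinian. By
(\ref{presentation}), $\Lambda$ is then a complete intersection of
dimension $j+1$, which proves (i).

In particular $p$ is not a zero divisor. By inseparability modulo $p$,
both $du/dz$ and $bw$ are divisible by $p$. Apply Lemma~\ref{small} to
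$A=\Lambda/(p\mm+\mm^i)$, with $i$ large, and $\eps=p$. It gives the
admissible pair $\psi$ of weight one. The residue classes of $u_1/p$ and
of the constant term of $bw/p$ are $\ell_1(\psi)$ and $\ell_2(\psi)$,
which are non-zero. Finally, $u$ has order $p$ modulo $\mm$.
\end{pf}

\subsection{Placing the poles}

Let $K$ be an algebraic closure of the fraction field of $W$, and fix
$\pi\in K$ with $\pi^{p-1}=p$. By a \emph{solution} we mean a local
$W$-homomorphism from $\Lambda$ to the ring of integers $\oo\subset K$
of a finite extension of $W[1/p]$, under which $b$ divides $u$. By
Proposition~\ref{ring}~(ii), there are finitely many solutions.

\begin{lem}\label{many}
There are at least $\frac1p\binom pj$ solutions.
\end{lem}
\begin{pf}
Let $\Lambda'=\Lambda\otimes_WW[\pi]$. By Proposition~\ref{ring}~(iii),
\[
\Phi(\zeta)=\pi^{-p}\big(u(\pi\zeta)-u_0\big)
\]
has coefficients in $\Lambda'$ which tend to zero. Its reduction over
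$k$ is $c_1\zeta^p+c_2\zeta$, with $c_1c_2\neq0$. The roots of this
additive polynomial form a group of order $p$.

Let $I$ be a set of $j$ of these roots, and let $m_I\in k$ be their
mean. Consider the equations
\[
\Phi(\zeta_\alpha)=c\quad(\alpha\in I)\,,\qquad
\sum_{\alpha\in I}\zeta_\alpha=0
\]
in the unknowns $\zeta_\alpha$ and $c$. Over $k$ they are solved by
$\zeta_\alpha=\alpha-m_I$. The Jacobian is invertible, as $c_2\neq0$ and
$p\nmid j$. By Hensel's lemma, we get $\zeta_\alpha,c\in\Lambda'$.

Now impose on $\Lambda'$ the $j$ equations
\[
b=\prod_{\alpha\in I}(z-\pi\zeta_\alpha)\,,\qquad u_0=-\pi^pc\,.
\]
Modulo $\pi$ they read $e_2=\dots=e_j=u_0=0$. By
Proposition~\ref{ring}~(i), the quotient is non-zero, finite and flat
over $W[\pi]$. So it has a point with values in some $\oo$. There $u$
vanishes at the $j$ distinct roots of $b$, and we have a solution. The
reductions of these roots divided by $\pi$ determine $I$ up to
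translation.
\end{pf}

\subsection{From solutions to curves}

\begin{lem}\label{isolated}
Each solution defines an isolated stable map to $Y_K$, of genus $\gamma$
and degree $\deg f_0+j\deg R$. A bounded number of solutions define the
same stable map.
\end{lem}
\begin{pf}
The formal curve algebraizes to a curve $X$ over $\oo$. Since $b\mid u$,
the series
\[
a=bw_0\,,\qquad u^*=u/b\,,\qquad v^*=v_0/b
\]
lie in the maximal ideal of $\oo[[z]]$. By Proposition~\ref{ring}~(iv),
$(a,b)=(p,b)$. Blow up this ideal in $X$; this does not change the
generic fibre. By (\ref{chart}), $(a,b,u^*,v^*)$ maps the formal
neighborhood of the exceptional curve to that of $R$, and this map
agrees with $f$ on the punctured disc. The two maps glue modulo each
power of $p$, by formal patching \cite{MB}. Grothendieck's existence
theorem then gives a morphism from the blow-up to $Y$. Its generic fibre
is a stable map $h:X_K\to Y_K$.

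The stable reduction $h_0$ of $h$ consists of $f_0$ and a tree of
rational curves attached at $r$, which maps into $R$. The degree of the
tree over $R$ is the number of poles of $w_0$ in the residue disc, which
is $j$. This gives the degree of $h$. We recover $(X,f)$ from $h$ by
contracting the tree in the stable model, and $B$ is the polar divisor
of $w$. So $h$ determines the solution up to an automorphism of
$(X_0,f_0)$. These automorphisms only act on the teeth, so their number
is bounded.

Suppose that $h$ is not isolated. The smoothing parameters of the nodes
of the tree, including its attaching node, are non-zero at $h$. So the
deformation ring of $h_0$ has infinitely many $K$-points at which they
are non-zero. Take such a point, defined over $\oo'$, and contract the
tree. We get a deformation $X'$ of $X_0$, and a map $f'$ lifting $f_0$
away from $r$.

Over $\Spec\oo'[[z]]$ the uncontracted model maps, formally, to the
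neighborhood of $R$. Pull back $\O(1)$ and the coordinates of
(\ref{chart}), and algebraize. Line bundles on the punctured spectrum of
$\oo'[[z]]$ are trivial. So we obtain $a,b,u^*,v^*\in\oo'[[z]]$, with
$a$ and $b$ coprime. As $w_0$ is finite on $C'$, the series $b$ has
non-zero reduction. Up to a unit it is therefore a distinguished
polynomial, and its degree is that of the tree, namely $j$. So
(\ref{local}) holds and $b\mid u$. Thus our point comes from a solution.
But there are only finitely many solutions, and each accounts for
finitely many points.
\end{pf}

\begin{lem}\label{images}
At most $p^{O(1)}$ of these stable maps have a given image $Z$.
\end{lem}
\begin{pf}
The domains have boundedly many components and nodes. A component is
either a copy of $R$, or its image specializes to a cycle containing a
linear curve. In the second case the image has geometric genus at least
$g\geq2$. By the Hurwitz formula, the normalized domain maps with
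bounded degree to the normalization $\widetilde Z$, which has bounded
genus and boundedly many components.

For each node, record whether its two branches map to the same point of
$\widetilde Z$, and if not, record the two points. Since $Z$ has degree
$O(p)$, only $O(p^2)$ points of $\widetilde Z$ lie over singular points
of $Z$. So there are $p^{O(1)}$ records. The maps with a given record
form a space which depends only on $\widetilde Z$ with its recorded
points. These spaces are the fibres of a morphism of finite type
independent of $p$, so they have boundedly many isolated points.
\end{pf}

Now we count. Let $g_0$ be a bound for $\gamma$. As $j-p/2$ is bounded,
Lemmas~\ref{many}, \ref{isolated} and \ref{images} give at least
$2^p/p^{O(1)}$ distinct curves in $Y_K$. They are images of isolated
stable maps of genus at most $g_0$ and degree at most
\[
p\,(\deg C+\deg R)+O(1)\,.
\]
Both $Y$ and $Y_K$ come from one variety over the algebraic closure of
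the field of definition chosen in Section~\ref{reduction}. Isolated
stable maps are defined over that field. So the same count holds on $Y$.
It holds for every large prime, and by Bertrand's postulate we may take
$p$ comparable to any large $d$. We have proved:

\begin{thm}\label{main}
Let $Y$ be a simply connected projective Calabi-Yau threefold which
contains a super-rigid rational curve. Then there are an integer $g_0$
and a constant $c>0$ such that, for all large $d$, at least $e^{cd}$
distinct curves in $Y$ are images of isolated stable maps of genus at
most $g_0$ and degree at most $d$.
\end{thm}

Taking the genus which occurs most often, we get:

\begin{cor}
For $Y$ as in Theorem~\ref{main}, there are a genus $\gamma$ and a
constant $c'>0$ such that $\overline M_\gamma(Y,\beta)$ has at least
$e^{c'H\cdot\beta}$ isolated points for infinitely many classes $\beta$.
\end{cor}
\begin{pf}
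There are only polynomially many pairs $(\gamma,\beta)$ with
$\gamma\leq g_0$ and $\beta$ effective of degree at most $d$.
\end{pf}

The theorem applies to every smooth quintic which contains a super-rigid
line, and so to a Zariski open set of quintics. It also applies to every
simply connected projective small resolution of a Calabi-Yau threefold
with at least one ordinary double point, since the exceptional curve
over such a point is super-rigid.

\end{document}
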